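\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\IP}{\mathbb{P}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\pp}{pp}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[lem]{Remark}

\begin{document}

\title{Difference Painlev\'e equations and $G$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We will show that the arithmetic growth of a solution of a difference Painlev\'e equation of type $D_4,E_6,E_7$ or $E_8$ detects whether its Lax operator is solved by $G$-functions. For an irreducible operator with rational exponents over a number field, the $n$th term has height $O(n^2)$ precisely when this is so. Otherwise the height has order $n^2$ times a divergent sum formed from the $p$-adic radii of convergence.
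\end{abstract}

\maketitle

\section{Introduction}

The discrete Painlev\'e equations classified by Sakai \cite{Sak} are non-autonomous versions of translation on an elliptic curve. If the parameters and initial values are algebraic numbers then so are all the terms of the solution, and one may ask how fast their logarithmic heights grow. Halburd \cite{Hal} proposed polynomial growth as a test of integrability (see also \cite{AH}). In the autonomous case N\'eron and Tate give the precise answer, $\hat h\,n^2+O(n)$. For a difference Painlev\'e equation the coefficients depend on $n$, so factorials appear, and one expects an extra factor $\log n$ unless they cancel.

On the other hand, for linear differential equations the cancellation of factorials is what defines Siegel's $G$-functions. Consider a Fuchsian system of rank $N\ge2$ over a number field $K$:
\begin{equation}\label{eq:sys}
\nabla=\frac{d}{dz}-A,\qquad A=\sum_{k=1}^m\frac{A_k}{z-a_k},\qquad \sum_1^m A_k=0 .
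\end{equation}
For a place $v$ over a prime $p$, normalised by $|p|_v=1/p$, let $R_v\le1$ be the generic radius of convergence of its solutions. Put
$$\rho(n)=\sum_{p\le n}\ \sum_{v\mid p}\kappa_v\log\frac1{R_v},\qquad \kappa_v=\frac{[K_v:\IQ_v]}{[K:\IQ]} .$$
One always has $\rho(n)\le\log n+O(1)$, and \eqref{eq:sys} is a \emph{$G$-connection} if $\rho$ is bounded. For an irreducible system, by theorems of Bombieri, Andr\'e and the Chudnovskys, this holds if and only if it has a nonzero solution in $G$-functions at an ordinary point \cite{And,DGS}. The Bombieri--Dwork conjecture says that these are the systems of geometric origin. Irreducible rigid systems with rational exponents are always $G$-connections, by Katz's work \cite{Kat}. Recognising them among nonrigid systems is a form of Dwork's accessory parameter problem (cf.\ \cite{Beu}).

The two subjects meet because the difference Painlev\'e equations of types $D_4,E_6,E_7,E_8$ are Schlesinger transformations of the simplest nonrigid systems. This is due to Boalch \cite{Boa} for the $E$ types (see also \cite{AB} for $E_6$). Writing $d_k$ for the number of distinct eigenvalues of $A_k$, the systems are as follows, each eigenvalue of $A_k$ having multiplicity $N/d_k$.

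\begin{center}
\begin{tabular}{|c|c|c|c|c|}\hline
type & $D_4$ & $E_6$ & $E_7$ & $E_8$\\\hline
$N$ & $2$ & $3$ & $4$ & $6$\\
$d_1,\ldots,d_m$ & $2,2,2,2$ & $3,3,3$ & $2,4,4$ & $2,3,6$\\\hline
\end{tabular}
\end{center}

The aim of this article is to show that the linear and the nonlinear cancellations happen together. We assume throughout that
\begin{itemize}
\item[(H)] the monodromy of \eqref{eq:sys} is irreducible, and each $A_k$ is non-scalar and diagonalisable with rational eigenvalues, no two of which differ by a nonzero integer.
\end{itemize}
Let $A^\nu$ be the Schlesinger transform of $A$ by an integer shift $\nu$ of the exponents, and let $n$ be the size of $\nu$. We call $\nu$ \emph{regular} if $A^\nu$ exists as a Fuchsian system. Let $h(A^\nu)$ be the height of the corresponding point of the moduli space. (Precise definitions are in section \ref{sn:heights}.) Thus a solution of a difference Painlev\'e equation is a sequence $A^{s\nu}$, $s\in\IZ$.

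\begin{thm}\label{thm:main}
Let $A$ satisfy {\rm(H)} and be of type $D_4,E_6,E_7$ or $E_8$, and let $\nu$ run over the regular shifts.

{\rm(a)} If $A$ is a $G$-connection then $h(A^\nu)=O(n^2)$.

{\rm(b)} If not, then $h(A^\nu)\asymp n^2\rho(n)$ for large $n$, and so $h(A^\nu)/n^2\to\infty$.

\noindent
Part {\rm(a)} holds for every system satisfying {\rm(H)}. In rank two, with any number of poles, such a system is a $G$-connection if and only if $h(A^\nu)=O(n^2)$.
\end{thm}

Behind this is an exact formula. In the four cases the height $\eta(\nu)$ of the space of Pad\'e approximants which effects the transformation is
\begin{equation}\label{eq:exact}
\eta(\nu)=\frac N2\,(\nu,\nu)\,\rho(n)+O(n^2),
\end{equation}
where $(\ ,\ )$ is the Weyl invariant form for which roots have square $2$.

Note that in the four cases \emph{any} infinite set of regular shifts detects the $G$-property. For example a solution which is an algebraic function of $s$ has height $O(\log s)$, so its Lax operator, if it satisfies (H), is a $G$-connection. Also the Bombieri--Dwork conjecture for these systems becomes the statement that every solution of at most quadratic growth comes from geometry.

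The closest earlier results concern algebraic functions. There Bombieri and Cohen \cite{BC} and Zannier \cite{Zan} found quadratic growth of the heights of Pad\'e approximants, using Jacobians. For the link between Pad\'e approximation and Schlesinger transformations see \cite{MT}. Our upper bounds are estimates of a kind familiar in the theory of $G$-functions, and the main work is in the lower bounds. The Chudnovskys \cite{CC} deduce the $G$-property from inexact approximants of height $O(n)$. We borrow their device, which goes back to Siegel and Shidlovskii, of differentiating one approximant to obtain a basis. However exact approximants are in general much larger, and we need to bound the resulting determinant from below at every place.

\vspace{3mm}

The article is arranged as follows. Section \ref{sn:example} exhibits both kinds of growth in the Painlev\'e VI phase spaces. Section \ref{sn:heights} defines the heights, and section \ref{sn:radii} collects the facts needed about radii of convergence. Section \ref{sn:wr} states a lower bound for Wronskians and uses it to solve an interpolation problem. Section \ref{sn:spec} treats the primes where the radius is small, by means of a spectral curve in characteristic $p$; this is where the affine Dynkin diagrams enter. Section \ref{sn:prod} adds up the local estimates. The bound underlying section \ref{sn:wr} is derived in the appendix.

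We do not prove the converse of (a) for the remaining systems of rank at least three, whose spectral curves may be reducible. Nor do we determine the $n^2$ term for $G$-connections.

\section{Two orbits in the Painlev\'e VI phase spaces}\label{sn:example}

We will begin with a case where $\rho$ can be computed. Let $P_1,P_2$ be monic quadratics with four distinct integer roots, and put $f=(P_1/P_2)^{1/4}$ and
$$A=\begin{pmatrix} f'/f & 1/P_2\\ 1/P_1 & -f'/f\end{pmatrix}.$$
This is of type $D_4$ with exponents $\pm1/4$. It has the solutions $e^{\pm\int\omega}(f,\pm1/f)$, where $\omega=dz/y$ on the elliptic curve $y^2=P_1P_2$. The local monodromies swap the lines spanned by these two solutions, and $\omega$ has a period with nonzero real part, so the monodromy is irreducible.

By Cartier's criterion the $p$-curvature of $d-\omega$ vanishes only if the trace of Frobenius of the curve is $1$ modulo $p$. This trace is even, since there is rational $2$-torsion, and has absolute value at most $2\sqrt p$. So for large $p$ the $p$-curvature of $A$ is not nilpotent, and $R_p=p^{-1/(p-1)}$. Hence $\rho(n)=\log n+O(1)$, and our results give
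$$\eta(\nu)=(\nu,\nu)\log n+O(n^2),\qquad h(A^\nu)\asymp n^2\log n .$$

Now keep the same poles and take the monodromy to be $i,i^{-1},j,j^{-1}$ in the quaternion group. By Plemelj's theorem (see \cite{AnB}) it is realised by a Fuchsian system, whose exponents are again $\pm1/4$ modulo $\IZ$. The solutions are algebraic, so this is a $G$-connection over a number field, and its orbit has height $O(n^2)$. Thus the rate of growth depends on the solution, and not just on the equation.

\section{Schlesinger transformations and their heights}\label{sn:heights}

Rescale $z$ so that the $a_k$ are algebraic integers. Write
$$Q=\prod_1^m(z-a_k),\qquad \partial=Q\nabla,\qquad \cR=K[z,1/Q],$$
and $t=z-a_k$ when the pole is understood. The letter $C$ and all implied constants may depend on $A$ and on the integer $c$ below, but not on $\nu$ or on the place $v$. The value of $C$ may change from line to line.

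There is a unique $Y_k\in\GL_N(K[[t]])$ with $Y_k(0)=1$ such that $Y_kt^{A_k}$ is a fundamental solution. Its coefficient of $t^j$ is obtained from the earlier ones by inverting $j-\operatorname{ad}A_k$. Since the exponents are rational, it follows that $Y_k^{\pm1}$ converges in some disc at every place, and that its coefficients up to order $2n$ are integral at all places over primes $p>Cn$.

A \emph{shift} is a tuple $\nu=(\nu_1,\ldots,\nu_m)$, where $\nu_k$ acts on each eigenspace of $A_k$ by an integer and $\sum\tr\nu_k=0$. Scalar shifts merely add scalars to the residues, so we always normalise $|\tr\nu_k|\le mN$. Let $n$ be the largest absolute value of an eigenvalue of the $\nu_k$, and assume $n\ge2$. The lattices
$$\La_k=Y_k\,t^{\nu_k}K[[t]]^N$$
are stable under $\partial$. They define a bundle $E_\nu$ of degree zero on $\IP^1$, equal to the trivial bundle away from the poles, on which $\nabla$ is a logarithmic connection.

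The shift is \emph{regular} if $E_\nu$ is trivial. In that case the \emph{Schlesinger transform} \cite{JM} is $A^\nu=X^{-1}(AX-X')$, where the columns of $X$ are a basis of $H^0(E_\nu)$. It is defined up to constant conjugation. We let $h(A^\nu)$ be the absolute logarithmic Weil height of the tuple of traces of all words of length at most $N^2$ in the residues of $A^\nu$. By Procesi and Razmyslov these traces generate the ring of invariants. In the four cases they are coordinates on Kronheimer's surfaces, cf.\ \cite{Boa}.

For the second height fix an integer $c\ge0$. Let $H\subset\cR^N$ consist of the vectors with poles of order at most $n$ at each $a_k$ and at most $c$ at infinity, and put
$$T=\bigoplus_1^m t^{-n}K[[t]]^N/\La_k,\qquad W=\ker(H\to T)=H^0(E_\nu(c\infty)).$$
We give $\cR$ the basis of partial fractions $(z-a_k)^{-j}$ ($j\ge1$) and $z^j$ ($j\ge0$). Let $\eta(\nu)$ be the Weil height of the resulting Pl\"ucker coordinates of $W\subset H$. (If $N=2$ and only $\nu_1$ is nonzero, then $t^nW$ consists of the pairs of polynomials of degree at most $n+c$ on which one row of $Y_1^{-1}$, in an eigenbasis of $A_1$, vanishes to order $2n$. These are Pad\'e approximants in the usual sense.)

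\begin{thm}\label{thm:eta}
There is an integer $c_0$, depending only on $m$ and $N$, with the following property. If $c\ge c_0$ and $A$ satisfies {\rm(H)}, then for all shifts
$$\eta(\nu)\le\frac12\Bigl(\sum_1^m d_k\tr\nu_k^2\Bigr)\rho(n)+O(n^2).$$
Equality holds, up to $O(n^2)$, in types $D_4,E_6,E_7,E_8$. If $N=2$ then $\eta(\nu)\ge(\min_k\tr\nu_k^2)\,\rho(n)-O(n^2)$.
\end{thm}

\begin{rmk}
In the four cases the shifts modulo scalars form the weight lattice, and the simple roots on the legs of the diagram are differences of eigenvalues \cite{Boa}. The legs span a subsystem $\prod A_{d_k-1}$ of full rank. So for traceless $\nu_k$ we have $(\nu,\nu)=\sum(d_k/N)\tr\nu_k^2$, and Theorem \ref{thm:eta} gives \eqref{eq:exact}.
\end{rmk}

\section{Radii of convergence}\label{sn:radii}

Let $\IC_v$ be the completed algebraic closure of $K_v$. For an element of $\cR\otimes\IC_v$, or a vector or matrix of them, let $|\cdot|_v$ be the largest absolute value of a coefficient.

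Call $v$ \emph{good} if it lies over a prime $p>p_0$, and \emph{bad} otherwise (so archimedean places are bad). Here $p_0>N$ is a large constant depending on $A$. In particular, at a good place the $a_k$ are distinct modulo $v$, the $A_k$ are integral, and a fixed eigenbasis $x_{k1},\ldots,x_{kN}$ of each $A_k$ is a basis of the standard lattice. At a good place $|\cdot|_v$ is the Gauss norm, and we extend it to all rational functions. At a bad place we only need crude estimates: for elements with poles of order $O(n)$, taking products, derivatives or principal parts costs a factor at most $e^{Cn}$.

Put $\nabla^{[j]}=\nabla^j/j!$. Then $R_v=\min(1,\liminf|\nabla^{[j]}(1)|^{-1/j})$, where $1$ is the identity matrix and the Gauss norm is used. The dual system has the same radius. Write $\eps_v=\log(1/R_v)$. At a good place $\nabla$ has norm at most $1$, so $\eps_v\le\log p/(p-1)$. We will quote the bound of Dwork and Robba (\cite{DR}, \cite[Ch.~IV]{DGS}), which at a good place says that the operator norms satisfy
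\begin{equation}\label{eq:DR}
|\nabla^{[j]}|_v\le j^{N-1}R_v^{-j}\qquad(j\ge1).
\end{equation}
With $D=t\nabla$ there are the standard identities
\begin{equation}\label{eq:id}
\binom{D+s}{j}=\sum_{i=0}^j\binom{s}{j-i}t^i\nabla^{[i]},\qquad
\frac{(z^2\nabla)^j}{j!}=\sum_{i=1}^j\binom{j-1}{i-1}z^{i+j}\nabla^{[i]}.
\end{equation}
Thus \eqref{eq:DR} also bounds these operators, for $s\in\IZ_p$. Finally if $A_kx=\la x$ then
\begin{equation}\label{eq:eig}
D(t^jY_kx)=(j-\la)\,t^jY_kx .
\end{equation}
The next lemma is a version of the transfer theorems of Christol and Dwork (cf.\ \cite[Ch.~V, VI]{DGS}). We give a proof since the exponent $d_k$ matters.

\begin{lem}\label{lem:transfer}
At a good place $Y_k^{\pm1}$ converges, and is bounded by $n^C$, on the disc $|t|\le R_v^{d_k}e^{-1/n}$.
\end{lem}

\begin{proof}
Let $P=\prod_\mu\binom{D+\mu-1}{L}$, where $\mu$ runs over the distinct eigenvalues of $A_k$. By \eqref{eq:eig}, $P$ kills $t^jY_kK^N$ for $1\le j\le L$. So if $A_kx=\la x$ then
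$$Px\equiv b\,Y_kx \pmod{t^{L+1}},\qquad b=\prod_\mu\binom{\mu-\la-1}{L}.$$
By (H) we have $b\neq0$. In each binomial coefficient the numerator has at most one more factor divisible by $p^i$ than the denominator, and it has none if $p^i>CL$. Hence $|b|_v\ge(CL)^{-d_k}$.

The vector $Px$ has no pole in $|t|<1$, so its Taylor coefficients are bounded by its Gauss norm. By \eqref{eq:DR} the coefficient of $t^L$ in $Y_k$ therefore has norm at most $(CL)^CR_v^{-d_kL}$. Now use $\sup_L(CL)^Ce^{-L/n}\le n^C$. For $Y_k^{-1}$ apply this to the dual system.
\end{proof}

\section{Wronskians and interpolation}\label{sn:wr}

For suitable constants $C$ and $C_0\ge p_0$, put
$$\beta_v=\begin{cases} Cn & v\text{ bad},\\ C(\log n+n\eps_v) & v\text{ good},\ p\le C_0n,\\ 0 & p>C_0n.\end{cases}$$
The operator $\partial$ acts on exterior powers as a derivation. The following quantitative form of irreducibility will be proved in the appendix.

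\begin{lem}\label{lem:irr}
Let $0<j<N$ and let $u$ be a polynomial of degree at most $n$, with values in $\bigwedge^j\IC_v^N$, satisfying the Pl\"ucker relations. Then
$$|u\wedge\partial u|_v\ge e^{-\beta_v}|u|_v^2,$$
where the wedge product is taken in $\bigwedge^2(\bigwedge^j\IC_v^N)$.
\end{lem}

Define $\Wr(y)=\det(y,\partial y,\ldots,\partial^{N-1}y)$, so that $\Wr(fy)=f^N\Wr(y)$ for any scalar function $f$.

\begin{prop}\label{prop:wr}
After enlarging the constants in $\beta_v$, we have $|\Wr(y)|_v\ge e^{-\beta_v}|y|_v^N$ for all $y\in H\otimes\IC_v$.
\end{prop}

\begin{proof}
Multiplying by $Q^n$ and scaling, we may suppose $y$ is a polynomial of degree $O(n)$ and norm $1$. Put $u_0=1$ and $u_j=y\wedge\partial y\wedge\cdots\wedge\partial^{j-1}y$. Then $\partial u_j=u_{j-1}\wedge\partial^jy$. Using an orthonormal basis adapted to the flag spanned by $y,\partial y,\ldots$ one finds
$$|u_j\wedge\partial u_j|=|u_{j-1}|\,|u_{j+1}|.$$
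This holds for the Gauss norm if $v$ is finite, and pointwise for the Hermitian norm if $v$ is archimedean. By Lemma \ref{lem:irr} the $u_j$ are nonzero, and the second differences of $\log|u_j|_v$ are at least $-C\beta_v$. The first two terms vanish, and $u_N=\Wr(y)$.
\end{proof}

\noindent{\bf Norms with radii.}\ At a good place we will choose radii $r_k\in[1/C,1]$. Let $|\cdot|_k$ be the multiplicative norm on rational functions with $|\sum b_jt^j|_k=\max|b_j|_vr_k^j$ for Laurent polynomials, and put
$$\|g\|=\max(|g|_v,|g|_1,\ldots,|g|_m).$$
The principal part $\pp_k(g)$ at $a_k$ satisfies $\|\pp_k(g)\|\le|g|_k$ for $g\in\cR$. So the partial fractions are an orthogonal basis, with $\|(z-a_k)^{-j}\|=r_k^{-j}$ and $\|z^j\|=1$. The operator $\partial$ does not increase any of these norms. At a bad place we put $r_k=1$ and $|\cdot|_k=\|\cdot\|=|\cdot|_v$.

Since $E_\nu$ has degree zero we can fix a nonzero $w\in H^0(E_\nu)$. By Proposition \ref{prop:wr} its Wronskian is nonzero.

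\begin{prop}\label{prop:int}
There is a $c_0=c_0(m,N)$ such that the following holds for $c\ge c_0$. Let $f_k$ be a vector of Laurent polynomials in $z-a_k$ with exponents in $[-n,n]$, for $k=1,\ldots,m$. Then there is $y\in H$ with $y-f_k\in\La_k$ for all $k$ and
$$\|y\|\le C_v\,\frac{\|w\|^N}{|\Wr(w)|_v}\,\max_k|f_k|_k .$$
Here $C_v=e^{Cn}$ if $v$ is bad, $C_v=C$ if $v$ is good, and $C_v=1$ if $v$ is good and all $r_k=1$. In particular $H\to T$ is onto, so $H^1(E_\nu(c_0\infty))=0$.
\end{prop}

\begin{proof}
For $g\in\cR$ and a tuple $f=(f_k)$ of elements of $\cR^N$, say that $y\in\cR^N$ \emph{solves} $(g;f)$ if $y-gf_k\in\La_k$ for all $k$. Let $F$ be the matrix with columns $w,\partial w,\ldots,\partial^{N-1}w$. These lie in every $\La_k$, so
$$y=F\sum_1^m\pp_k\bigl(\adj(F)f_k\bigr)$$
solves $(\Wr(w);f)$. Its norm is at most $C_v\|w\|^N\max|f_k|_k$, and its order of pole at infinity is bounded in terms of $m$ and $N$.

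It remains to remove the factor $\Wr(w)$, for which there are two rules. First, a solution of $(g;g_1f)$ is a solution of $(gg_1;f)$. Secondly, if $y$ solves $(g;f)$ and $y_1$ solves $(g;\partial f)$, then $\partial y-y_1$ solves $(Qg';f)$. So if we can solve $(g;f)$ for all $f$, then we can do the same with $g$ replaced by $zg$, $Q^{\pm1}g$ or $g'$. Each such step costs a factor $C_v$, and raises the order of pole at infinity by at most $m-1$.

Now $P=Q^{mN}\Wr(w)$ is a polynomial, because $\det F$ vanishes to order at least $\tr\nu_k$ at $a_k$. Its degree is bounded in terms of $m$ and $N$, and we take $p_0$ larger than this bound. Its coefficient of $z^i$ is
$$\sum_j\frac{(-z)^j}{i!\,j!}\,P^{(i+j)}(z).$$
Thus in a bounded number of steps we solve $(g;f)$ with $g$ the largest coefficient of $P$, and we divide by $g$. The resulting $y$ has poles of order at most $n$ at $a_k$, since $y-f_k\in\La_k$.
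\end{proof}

\begin{rmk}\label{rmk:reg}
If $A_m$ has distinct eigenvalues then every shift is within bounded distance of a regular one, by Plemelj's argument. Subtract $c_0+1$ from $\nu_m$ to get a bundle $E$ with $H^1(E(-\infty))=0$. If $E(-\infty)$ has a nonzero section then it has one not vanishing at $a_m$. So increasing a suitable eigenvalue of $\nu_m$ by $1$ lowers both $\deg E$ and $h^0(E(-\infty))$ by $1$. After $N(c_0+1)$ steps both are zero, and $E$ is trivial.
\end{rmk}

\section{Spectral curves and affine Dynkin diagrams}\label{sn:spec}

The term $n\eps_v$ in $\beta_v$ will be harmless if $\eps_v=O(p^{-2}\log p)$, but otherwise it would swamp the main term. Here we will remove it at the remaining primes. Throughout this section $v$ is good, $p\le C_0n$, and $A$ either has rank two or is of one of the four types.

\vspace{2mm}
\noindent{\bf Divided $p$-curvature.}\ Let $K'$ be a finite extension of $K_v$, which we enlarge as needed, with uniformiser $\varpi$ and residue field $\IF$. Let $\cO\subset K'(z)$ be the valuation ring of the Gauss norm, so that $\cO/\varpi=\IF(z)$. The operator $\Psi=\nabla^{[p]}$ commutes with $\nabla$, and
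\begin{equation}\label{eq:comm}
\Psi f-f\Psi=\sum_{i=1}^p\frac{f^{(i)}}{i!}\,\nabla^{[p-i]}\in\cO[\nabla]\qquad(f\in\cO).
\end{equation}
We use $\Psi$ in place of a Frobenius antecedent. The following construction imitates the saturated lattices of G\'erard and Levelt \cite{GL}.

\begin{lem}\label{lem:lattice}
There is a number $\Theta\in[1,p]$ with
\begin{equation}\label{eq:Theta}
R_v^{-p}\le\Theta\,p^{1/(p-1)}
\end{equation}
and with the following property. If $\Theta>1$ then there are $\theta\in K'$ with $|\theta|_v=\Theta$, and a lattice $\cO^N\subset\cL\subset p^{-N}\cO^N$ stable under $\nabla$ and $\Psi/\theta$, such that $\Psi/\theta$ induces a non-nilpotent $\IF(z)$-linear endomorphism $\psi$ of $\cL/\varpi\cL$.
\end{lem}

\begin{proof}
For $1<|\theta|_v\le p$ let $\cL_j$ be the $\cO$-span of the vectors $(\Psi/\theta)^ie_l$ with $i\le j$, where the $e_l$ are the standard basis. By \eqref{eq:comm} and induction, $\nabla\cL_j\subset\cL_j$ and $(\Psi/\theta)\cL_j\subset\cL_{j+1}$. Call $\theta$ \emph{large} if $\cL=\bigcup\cL_j$ is bounded. For example $1/p$ is large.

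If $\theta$ is large then $\Psi/\theta$ acts linearly on $\cL/\varpi\cL$, by \eqref{eq:comm}. Cayley--Hamilton and Nakayama's lemma then give $\cL=\cL_{N-1}\subset p^{-N}\cO^N$. Thus $\theta$ is large if and only if $\cL_N=\cL_{N-1}$. Comparing maximal minors, this is a closed condition on $|\theta|_v$, whose boundary points lie in $p^\IQ$. Let $\Theta$ be the infimum of $|\theta|_v$ over large $\theta$. If $\Theta>1$ it is attained. If the corresponding $\psi$ were nilpotent we would have $(\Psi/\theta)^N\cL\subset\varpi\cL$, and a smaller $\theta$ would be large.

In all cases $|\Psi^ie_l|_v\le p^N\Theta^i$. For $0\le j<p$ the operator $\nabla^{[pi+j]}$ is a unit times $\nabla^j\Psi^i/i!$, and \eqref{eq:Theta} follows.
\end{proof}

Suppose for the rest of this section that $\Theta>1$. Call $a_k$ \emph{ramified} if $\det(t^p\psi)$ vanishes there to order exactly $pN/d_k$.

\begin{lem}\label{lem:curve}
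The characteristic polynomial of $\psi$ is irreducible over $\IF(z)$. In the four types every pole is ramified. In rank two at least one is.
\end{lem}

\begin{proof}
Take a point of $\IP^1$ over $\IF$, and consider the elements of $\cL$ with no pole in its residue disc. They form a submodule of $p^{-N}\cO_0^N$, where $\cO_0$ is the noetherian local ring of that point in $\IP^1$ over the integers of $K'$. Their image in $\cL/\varpi\cL$ is thus a lattice over $\cO_0/\varpi$. Any endomorphism preserving this lattice has eigenvalues integral at the point.

Away from the $a_k$ and $\infty$ this applies to $\psi$. At $\infty$ the operator $(z^2\nabla)^p/(p!\,\theta)$ preserves the module, and by \eqref{eq:id} it induces $z^{2p}\psi$. At $a_k$ use
$$t^{-p}\prod_\mu\frac1\theta\binom{D+\mu}{p}.$$
By \eqref{eq:eig} the product maps $K'[[t]]^N$ into $t^pK'[[t]]^N$, so no pole is created. By \eqref{eq:id} this operator preserves $\cL$ and induces $t^{-p}(t^p\psi)^{d_k}$. Therefore $\sigma_j=\tr\bigwedge^j\psi$ has poles only at the $a_k$, of orders at most $pj(1-1/d_k)$, and it vanishes to order at least $2pj$ at infinity.

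In the four types
$$\sum_1^m\Bigl(1-\frac1{d_k}\Bigr)=2,\qquad d_m=N.$$
So if $\sigma_j\ne0$ then all these bounds are attained, and $N$ divides $j$. Since $\psi$ is not nilpotent, $\sigma_N\neq0$ and every pole is ramified. The characteristic polynomial is $x^N\pm\sigma_N$. It is irreducible because the order $-p(N-1)$ of $\sigma_N$ at $a_m$ is prime to $N$.

In rank two we use that $\psi$ commutes with $\nabla$, so that $\sigma_j\in\IF(z^p)$. Then $\sigma_1$ has no poles, and so is zero. Thus $\sigma_2\ne0$, and it has a pole at some $a_k$, necessarily of order $p$. This pole is ramified, and $x^2+\sigma_2$ is irreducible since $p$ is odd.
\end{proof}

\noindent{\bf Consequences for the approximants.}\ Choose $r_k=R_v^{d_k}e^{-1/n}$ at the ramified poles, and $r_k=1$ at any others.

\begin{prop}\label{prop:small}
For all $y\in W\otimes K_v$ we have
$$|\Wr(y)|_v\ge n^{-C}|y|_v^N\qquad\text{and}\qquad \|y\|\le n^C\,p^{Cn/p^2}\,|y|_v .$$
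\end{prop}

\begin{proof}
Let $V\subset K'(z)^N$ be a proper nonzero subspace, and let $\delta\le1$ be the norm of the linear map $V\to K'(z)^N/V$ induced by $\nabla$. The sum of $V\cap\cO^N$ and the ball of radius $\delta$ is $\nabla$-stable. Hence $\Psi/\theta$ maps $V\cap\cL$ to within $p^{N+1}\delta$ of $V$. If $p^{N+1}\delta<1$, the reduction of $V\cap\cL$ is then $\psi$-stable, contrary to Lemma \ref{lem:curve}. So $\delta\ge p^{-N-1}\ge n^{-C}$. For the span of $y,\ldots,\partial^{j-1}y$ we have $\delta=|u_{j-1}|_v|u_{j+1}|_v/|u_j|_v^2$, in the notation of Proposition \ref{prop:wr}. The first inequality follows as it did there.

For the second, fix a ramified pole and drop the index $k$ from $d_k$ and $r_k$. We will build an approximate basis of $t^n\La_k$ on the whole residue disc. Let $\nu_\mu$ be the value of $\nu_k$ on the $\mu$-eigenspace of $A_k$, and put
$$M_\mu=\Bigl\lceil\frac{n+\nu_\mu}{p}\Bigr\rceil,\qquad M=\sum_\mu M_\mu,\qquad P=\prod_\mu\prod_{i=0}^{M_\mu-1}\binom{D+\mu-ip}{p}.$$
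The multiplicities are equal and $\tr\nu_k$ is bounded, so $pM=dn+O(p)$. By \eqref{eq:eig}, if $A_kx=\la x$ then $P$ multiplies $t^jY_kx$ by a $p$-adic integer, which is zero for $0\le j<pM_\la$. In particular $P$ maps $K'[[t]]^N$ into $t^n\La_k$.

Choose a basis of $\cL$ among the vectors $t^{pi}(\Psi/\theta)^ie_l$ with $i<N$, and let $S$ be the matrix with these columns. It has no pole in $|t|<1$, its determinant has $O(p)$ zeros, $|S|_v\le p^N$ and $|S^{-1}|_v\le1$. Let $\Phi$ be the result of applying $P$ to the columns of $S$. Expanding $S$ in the vectors $t^jY_kx$ and using Lemma \ref{lem:transfer}, we get
\begin{equation}\label{eq:Phi1}
|\Phi|_k\le n^C .
\end{equation}
On the other hand, by \eqref{eq:id}, $\Phi=\theta^MSU$ where $U\in\GL_N(\cO)$ reduces to the matrix of $(t^p\psi)^M$. Hence
\begin{equation}\label{eq:Phi2}
|\Phi^{-1}|_v\le\Theta^{-M}.
\end{equation}
The number of zeros minus poles of $\det U$ in $|t|<1$ is the order of its reduction at $t=0$, namely $MpN/d$. So $\det\Phi$ has $Nn+O(p)$ zeros in this disc.

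Now $t^ny$ and the columns of $\Phi$ have no pole in the disc, and they lie in $t^n\La_k$. The determinant of any $N$ of them vanishes to order at least $Nn+\tr\nu_k$ at $t=0$. By Cramer's rule each entry of $\Phi^{-1}t^ny$ therefore has only $O(p)$ poles in the disc. A rational function $g$ with at most $b$ poles in the disc satisfies $|g|_k\le r^{-b}|g|_v$. With \eqref{eq:Phi1} and \eqref{eq:Phi2} this gives
$$|y|_k\le n^C\,r^{-n-Cp}\,\Theta^{-M}\,|y|_v .$$
Finally $R_v^{-p}\le p^2$ and $p\le C_0n$, so $r^{-p}\le n^C$ and $M=O(n/p)$. By \eqref{eq:Theta},
$$r^{-n}\Theta^{-M}\le n^C\bigl(R_v^{-p}/\Theta\bigr)^M\le n^Cp^{M/(p-1)}\le n^Cp^{Cn/p^2},$$
as required.
\end{proof}

\section{The product formula}\label{sn:prod}

We can now put the places together, first for $\eta$ and then for $h$.

\begin{proof}[Proof of Theorem \ref{thm:eta}]
The space $T$ has dimension $mNn$. It has two bases, given by the classes of
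$$t^jY_kx_{ki}\qquad\text{and of}\qquad t^jx_{ki}\qquad(-n\le j<\nu_{ki}),$$
where $\nu_kx_{ki}=\nu_{ki}x_{ki}$. They differ by a unipotent matrix. Choose a basis of $W$, and let $\omega$ be its exterior product. By Proposition \ref{prop:int} we can extend it to a basis of $H$ by lifting either basis of $T$. Let $\tau\in K^*$ be the determinant of this basis of $H$ with respect to the partial fractions. The product formula gives
$$\eta(\nu)=\sum_v\kappa_v\eta_v,\qquad \eta_v=\log|\omega|_v-\log|\tau|_v .$$

Fix $v$ and radii $r_k$. Give $H$ the norm $\|\cdot\|$ and $T$ the quotient norm. (At archimedean places use the Euclidean norm on $H$ instead; this does not affect any estimate below.) Let $V$ be the volume of either basis of $T$, divided by $\prod_{k,i,j}r_k^j$. Volumes multiply in exact sequences, so
\begin{equation}\label{eq:vol}
\log\|\omega\|-\log|\tau|_v=\frac12\sum_1^m\tr(\nu_k^2-\nu_k)\log\frac1{r_k}-\log V .
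\end{equation}
Hadamard's inequality bounds $V$ in both directions:

\noindent$\bullet$ The coordinates of the class of $y$ in the first basis are Laurent coefficients of $Y_k^{-1}y$. If the coefficient of $t^j$ is always at most $Br_k^{-j}\|y\|$, then $V\ge B^{-mNn}$.

\noindent$\bullet$ If each member $t^jx_{ki}$ of the second basis has a lift of norm at most $Br_k^j$, then $V\le B^{mNn}$. Such lifts are supplied by Proposition \ref{prop:int}.

If $v$ is bad then, by Proposition \ref{prop:wr}, both apply with $B=e^{Cn}$, so $\eta_v=O(n^2)$. If $p>C_0n$, with $C_0$ large enough, both apply with $r_k=1$ and $B=1$, so $\eta_v=0$.

There remain the good places with $p\le C_0n$. Write $\mathcal E_p=n\log n+n^2p^{-2}\log p$. Take $r_k=R_v^{d_k}e^{-1/n}$ for all $k$. By Lemma \ref{lem:transfer} the first bound applies with $B=n^C$. Since $|\omega|_v\le\|\omega\|$, we get
$$\eta_v\le\frac12\sum_1^md_k\tr(\nu_k^2)\,\eps_v+O(\mathcal E_p).$$

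For the lower bound suppose that $A$ has rank two or is of one of the four types. If $\Theta=1$ then $\eps_v=O(p^{-2}\log p)$ by \eqref{eq:Theta}. Taking $r_k=1$, Propositions \ref{prop:wr} and \ref{prop:int} give $\eta_v\ge-O(n\beta_v)=-O(\mathcal E_p)$. In this case $n^2\eps_v=O(\mathcal E_p)$ as well.

If $\Theta>1$ take the radii of Proposition \ref{prop:small}. That proposition and Proposition \ref{prop:int} give $\log V\le O(\mathcal E_p)$. Since $\dim W=N(c+1)$ is fixed, it also gives $\log\|\omega\|\le\log|\omega|_v+O(\mathcal E_p)$. So by \eqref{eq:vol}
$$\eta_v\ge\frac12\sum_{a_k\text{ ramified}}d_k\tr(\nu_k^2)\,\eps_v-O(\mathcal E_p).$$

Now sum over $v$, using Lemma \ref{lem:curve}. Chebyshev's estimate gives $\sum_{p\le C_0n}\mathcal E_p=O(n^2)$, and Mertens' estimate gives $\rho(C_0n)=\rho(n)+O(1)$. The bad places contribute $O(1)$ to $\rho$. All three statements follow.
\end{proof}

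\begin{prop}\label{prop:compare}
For any system satisfying {\rm(H)} and all regular shifts,
$$h(A^\nu)\le C\eta(\nu)+O(n)\qquad\text{and}\qquad\eta(\nu)\le C\,h(A^\nu)+O(n\log n).$$
\end{prop}

\begin{proof}
For any choice of gauge matrix, $\det X=g\prod(z-a_k)^{\tr\nu_k}$ with $g$ a nonzero constant. First normalise $X(\infty)=1$, so $g=1$. Taking polynomial parts is an isomorphism from $W$ to the polynomial vectors of degree at most $c$, and the columns of $X$ are the preimages of the $e_l$. So the coefficients of $X$ are ratios of Pl\"ucker coordinates of $W$, with a common denominator. Evaluating $A^\nu=X^{-1}(AX-X')$ at $m$ fixed ordinary points gives the first inequality.

For the second, note that the trace invariants separate the conjugacy classes of irreducible tuples of matrices. By noetherian induction there are finitely many locally closed subvarieties over $\overline\IQ$, together meeting every such class, on which the map given by the invariants is quasi-finite. Heights are comparable along quasi-finite maps. So we may choose $X$ over $\overline\IQ$ such that the entries of the residues $A^\nu_k$ have height at most $C(h(A^\nu)+1)$.

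Now $\Wr(Xe_l)$ is $\det X$ times the Wronskian of $e_l$ for the system $A^\nu$. The latter is a polynomial of bounded degree in $z$ and the entries of the $A^\nu_k$. Proposition \ref{prop:wr} then gives, at every place,
$$N\log|X|_v\le C\beta_v+\log|g|_v+C\log^+\max_k|A_k^\nu|_v .$$
Since $\sum\kappa_v\beta_v=O(n\log n)$, the projective height of the coefficients of $X$ is at most $Ch(A^\nu)+O(n\log n)$. Finally $W$ has the basis $z^jXe_l$, $0\le j\le c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $\sum d_k\tr\nu_k^2\asymp n^2$, so (a) and (b) follow from Theorem \ref{thm:eta} and Proposition \ref{prop:compare}. Part (a) uses only the upper bounds, which hold for every system. In rank two, Remark \ref{rmk:reg} gives for each large $s$ a regular shift in which every $\nu_k$ has eigenvalues $\pm s+O(1)$. If $A$ is not a $G$-connection then $h(A^\nu)/n^2\to\infty$ along these shifts.
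\end{proof}

\appendix
\section{Nearly invariant subspaces}

In this appendix we will prove Lemma \ref{lem:irr}. Fuchs' relation bounds the degree of an invariant subbundle in terms of the exponents. The idea is that a $p$-adic approximation to this relation is already exact, since both sides are rational numbers of small height.

We keep the letters $A$ and $\nabla$ for the system induced on $\bigwedge^j$. Normalise $|u|_v=1$, let $u_1$ be a coordinate of $u$ of norm $1$, and put $\delta=|u\wedge\partial u|_v$. Let $n_0$ bound $|\sum_1^m\mu_k|$ for all choices of an exponent $\mu_k$ at each $a_k$.

\vspace{2mm}
\noindent{\bf Bounded degree.}\ For vectors $u$ of degree at most $n_0$, the coefficients of $u\wedge\partial u$ and of the Pl\"ucker quadrics are finitely many quadratic forms over $K$ in the coefficients of $u$. A nonzero common zero would give a proper nonzero $\nabla$-invariant subspace, contrary to (H). By the Nullstellensatz:
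\begin{itemize}
\item[$(*)$] if $\deg u\le n_0$ and $|u|_v=1$, then one of these forms has absolute value at least $\gamma_v>0$, where $\gamma_v=1$ for almost all $v$.
\end{itemize}
We take $p_0$ so large that $\gamma_v=1$ at good places.

\vspace{2mm}
\noindent{\bf Large primes.}\ Suppose $p>C_0n$ and $\delta<1$. Reduce $u$ modulo $v$ and divide by the highest common factor of its entries. This gives a vector $\bar u$ of degree $e\le n$, with $\partial\bar u=g\bar u$ for a polynomial $g$. The form $g\,dz/Q$ has residue $-\mu_k$ at $a_k$, for some exponent $\mu_k$, and residue $-e$ at infinity. So $e+\sum\mu_k\equiv0$ modulo $p$. For $C_0$ large this forces $e+\sum\mu_k=0$. Then $e\le n_0$, contradicting $(*)$.

\vspace{2mm}
\noindent{\bf Archimedean places.}\ Fix based loops generating the fundamental group, made of horizontal and vertical segments. By Cartan's lemma $|u_1(z)|\ge e^{-Cn}$ in a fixed large disc, outside discs whose radii have a prescribed small sum. A small translate of the system of loops avoids these discs. Let $Y$ be a fixed fundamental solution, induced from one of \eqref{eq:sys}. Along the translated loops the point $[Y^{-1}u]$ of the Grassmannian moves with speed at most $\delta e^{Cn}$. So each monodromy generator moves its initial value by at most $\delta e^{Cn}$. The monodromy has no fixed point on the compact Grassmannian, and hence $\delta\ge e^{-Cn}$.

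\vspace{2mm}
\noindent{\bf Local solutions at the other places.}\ If $v$ is good put $\varrho=R_v^Ne^{-1/n}$. If $v$ is finite and bad let $\varrho\le1/e$ be a sufficiently small constant. Put $B=n\varrho^{-n}$. Then $\log(1/\varrho)\ge1/n$ and $\log B\le Cn$, and we must show that $\delta\ge B^{-C}$. Suppose instead that $\delta$ is less than a sufficiently high power of $1/B$. We write $\approx$ for equality up to an error of norm at most $\delta B^C$.

We will use two kinds of disc $|t|\le\sigma$, where now $t=z-b$:

\noindent$\bullet$ $b=a_k$ and $\sigma=\varrho$;

\noindent$\bullet$ $|b-a_k|\ge\varrho^2$ for all $k$, and $\sigma=\varrho^3$.

\noindent(If $|b|>1$ or $b=\infty$, use the coordinate $1/z$ and the vector $z^{-n}u$ instead.) On each disc there is a fundamental solution $Yt^J$, where $J=\operatorname{diag}(\la_l)$ is the matrix of exponents and $Y^{\pm1}$ is holomorphic and bounded by $n^C$. At bad places this is the choice of $\varrho$. At good places, for the first kind of disc, it is Lemma \ref{lem:transfer}. For the second kind take $J=0$ and $Y(b)=1$. For the original system the Taylor coefficients of $Y^{-1}$ are the values of $\nabla^{[i]}(1)$ at $b$. As $Q^i\nabla^{[i]}(1)$ is a polynomial, \eqref{eq:DR} bounds them by $i^{N-1}(R_v\varrho^2)^{-i}$. This suffices, and we bound $Y$ by duality and pass to exterior powers.

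Let $|\cdot|_s$ denote the norm on the circle $|t|=s$.

\begin{lem}\label{lem:local}
For each such disc there are a radius $s\in[\sigma\varrho,\sigma]$, an exponent $\mu$ and a holomorphic vector $y$, such that $t^\mu y$ is a solution and $u/u_1\approx y/y_1$ on $|t|=s$. Neither $u_1$ nor $y_1$ vanishes on this circle, and $y_1$ has at most $n^C$ zeros inside it.
\end{lem}

\begin{proof}
Put $x=Y^{-1}u$. For $\sigma\varrho\le s\le\sigma$ we have $|u_1|_s\ge s^n$, so $B^{-C}\le|x|_s\le B^C$. Also $|x\wedge(tx'-Jx)|_s\le\delta B^C$.

The function $\log|x|_s$ of $\log s$ is convex and piecewise linear with non-negative integer slopes. On the lower half of the interval its slopes are at most $C\log B/\log(1/\varrho)\le n^C$. So this half contains an open interval, of logarithmic length at least $n^{-C}$, on which $|x|_s$ is attained by a single monomial of one coordinate $x_i$. Then $x_i$ has no zero on the corresponding annulus. The Laurent series $g_l=x_l/x_i=\sum_e g_{le}t^e$ have norm at most $1$ there, and $tg_l'-(\la_l-\la_i)g_l\approx0$. For $s$ in the middle third of the interval it follows that
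$$|e-\la_l+\la_i|_v\,|g_{le}|_v\,s^e\le\delta B^C\exp(-|e|\,n^{-C}).$$
The first factor is either zero or at least $1/(C(|e|+1))$. Hence $g_l\approx c_lt^{\la_l-\la_i}$ for constants $c_l$, with $c_l=0$ unless $\la_l-\la_i\in\IZ$.

Let $\mu$ be the least exponent congruent to $\la_i$ modulo $\IZ$, and put $y=Y\sum_lc_lt^{\la_l-\mu}e_l$. Then $t^\mu y$ is a solution and $u/x_i\approx t^{\mu-\la_i}y$. Since $|u_1/x_i|_s\ge B^{-C}$, we get $|y_1|_s\ge B^{-C}$ and $u/u_1\approx y/y_1$. As $|y|_\sigma\le B^C$, the slope estimate used above also bounds the number of zeros of $y_1$. Finally choose $s\in p^\IQ$ avoiding the finitely many circles containing zeros.
\end{proof}

\noindent{\bf Sum of residues.}\ Put $f=u/u_1$. Apply Lemma \ref{lem:local} at each $a_k$, and then at each pole of $f$ outside the $m$ discs $|t|\le s$ so obtained. Discarding discs contained in others leaves finitely many disjoint discs, including those $m$, which contain all the poles of the rational form $(Af)_1\,dz$. On the boundary of each,
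$$(Af)_1\,dz\approx\frac{(Ay)_1}{y_1}\,dz=\frac{dy_1}{y_1}+\mu\,\frac{dt}{t}.$$
Let $Z\le n^C$ be the total number of zeros of the functions $y_1$ in their discs. The residue theorem and the ultrametric inequality give
$$Z+\sum_1^m\mu_k\approx0 .$$
The left side is a rational number of bounded denominator and of size at most $n^C$. So it is zero, and $Z\le n_0$.

Now replace the principal part of $f$ in each disc by that of $y/y_1$. This gives a rational vector $\tilde f$ whose polar divisor has degree at most $Z$. The principal part of a function in a disc is bounded outside the disc by the norm of the function on the boundary. So $\tilde f\approx f$ for the Gauss norm. Clearing the denominator of $\tilde f$ gives a polynomial vector of norm $1$ and degree at most $n_0$, on which all the quadratic forms in $(*)$ are $\approx0$. This contradicts $(*)$, and completes the proof of Lemma \ref{lem:irr}.\qed

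\end{document}
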